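\documentclass[reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EX}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cube}{\{-1,1\}}
\DeclareMathOperator{\infl}{Inf}
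\DeclareMathOperator{\size}{size}

\title{A sharp switching lemma for De Morgan formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a Boolean function $f$ and a random restriction which leaves each variable free with probability $p$. We show that if $f$ is computed by a De Morgan formula of size $L$, then the restricted function has decision tree depth at least $t$ with probability at most $(Cp\sqrt{L/t})^t$. The bound is sharp up to the value of $C$. In particular, such formulas have criticality $O(\sqrt L)$, which answers a question of Rossman. We derive this from a switching lemma for quantum query algorithms: the criticality of a Boolean function is at most a constant times its quantum query complexity.

Rossman also asked whether a switching lemma for degree always implies one for decision tree depth. We show that it does not, but that it does if it survives conditioning on downward closed events. Our main tool is the influence of a set of variables, localised to an arbitrary subset of the hypercube.
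\end{abstract}

\maketitle

\section{Introduction}

Consider $f\colon\cube^n\to\cube$ and $p\in[0,1]$. A \emph{$p$-random restriction} $\rho$ treats the variables independently: each stays free with probability $p$, and is otherwise fixed to a uniformly random sign. We write $\PP_p$ for its law, $f_\rho$ for the resulting function of the free variables, and $D(f_\rho)$ for the least depth of a decision tree computing $f_\rho$. Following Rossman \cite{Ros19}, for $\lambda\geq1$ we call $f$ \emph{$\lambda$-critical} if
\begin{equation}\label{eq:crit}
\PP_p\big(D(f_\rho)\geq t\big)\leq(p\lambda)^t\qquad\text{for all }p\in[0,1]\text{ and all integers }t\geq1.
\end{equation}
The least such $\lambda$ is the \emph{criticality} of $f$. In this language, H\aa stad's switching lemma \cite{H86} reads as follows.

\begin{theorem}[Switching lemma]
Every DNF or CNF of width $w\geq1$ is $5w$-critical.
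\end{theorem}

A bound on the criticality controls the decision tree size, the correlation with parity and the Fourier tails of a function all at once \cite{Ros19}. Optimal bounds are known for bounded depth circuits and formulas, see \cite{H14,Ros19,HMS23}.

This paper concerns formulas of unbounded depth. A \emph{De Morgan formula} is a binary tree with AND and OR gates at the inner nodes and literals at the leaves. Its \emph{size} is the number of leaves.

There is also an algebraic version of \eqref{eq:crit}. We call $f$ \emph{$\lambda$-degree-critical} if \eqref{eq:crit} holds with the Fourier degree $\deg f_\rho$ in place of $D(f_\rho)$. Since $\deg\leq D$, this is a weaker property.

\subsection{Criticality results}
Let us review what is known about restrictions of a formula of size $L$.

H\aa stad \cite{H98} proved that the shrinkage exponent of De Morgan formulas is $2$. Tal \cite{T14} sharpened this, showing that the expected formula size of $f_\rho$ is $O(p^2L+p\sqrt L)$. For $D(f_\rho)$ this gives a tail of order $1/t$. Shrinkage with high probability is known for restrictions which take special care of the frequently occurring variables, see \cite{S10,IMZ12,KRT17}. For the degree, exponential tails hold under $\PP_p$ itself.

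\begin{theorem}[Tal \cite{T14,T17}]\label{thm:tal}
Every De Morgan formula of size $L$ is $O(\sqrt L)$-degree-critical.
\end{theorem}

The inequality $D=O(\deg^3)$ of Midrijanis \cite{M04} turns this into a tail bound for $D(f_\rho)$, but with an exponent of order $t^{1/3}$ in place of $t$. At the end of \cite{Ros19}, Rossman asks the following two questions.
\begin{enumerate}
\item[(Q1)] Is every $\lambda$-degree-critical function $O(\lambda)$-critical?
\item[(Q2)] Is every De Morgan formula of size $L$ an $O(\sqrt L)$-critical function?
\end{enumerate}

Theorem~\ref{thm:tal} comes from the bound $Q(f)=O(\sqrt L)$ of Reichardt \cite{R11}, where $Q$ is the bounded-error quantum query complexity. Restriction lemmas for quantum algorithms were proved by Aaronson, Ingram and Kretschmer \cite{AIK22}. Very recently, Wang \cite{W26} proved a switching lemma for bounded polynomials by means of fractional certificates. These results apply also to acceptance probabilities which are not Boolean, and they hold for every choice of the values of the fixed variables.

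No lemma of that kind can be linear in $Q(f)$, and so none can answer (Q2). Indeed, the OR of $n$ bits has $L=n$ and $Q=\Theta(\sqrt n)$. If all the fixed variables are false and $p\leq1/n$, then it stays non-constant with probability of order $pn$.

\subsection{Main results}

We answer (Q2) in the affirmative, with a bound which is stronger than the one asked for.

\begin{theorem}\label{thm:formula}
There is a universal constant $C_1\geq1$ with the following property. If $f$ is computed by a De Morgan formula of size at most $L$, then for every $p\in[0,1]$ and every integer $t\geq1$,
\[
\PP_p\big(D(f_\rho)\geq t\big)\leq\Big(C_1\,p\sqrt{L/t}\Big)^t .
\]
In particular, $f$ is $C_1\sqrt L$-critical.
\end{theorem}

Thus $D(f_\rho)<t$ with probability at least $1-2^{-t}$ as soon as $t\geq4C_1^2p^2L$, no matter how often the variables occur in the formula. For $t>L$ the probability in the theorem is zero. In all the remaining cases the bound is sharp.

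\begin{theorem}\label{thm:sharp}
For all integers $1\leq t\leq L$ there is a function $f$, computed by a De Morgan formula of size at most $L$, such that for every $p\in[0,1]$,
\[
\PP_p\big(D(f_\rho)\geq t\big)\geq\Big(\tfrac14\min\big\{1,\,p\sqrt{L/t}\big\}\Big)^t .
\]
\end{theorem}

We deduce Theorem~\ref{thm:formula} in Section~\ref{sec:formula} from the next result, which we prove in Section~\ref{sec:quantum}.

\begin{theorem}\label{thm:quantum}
There is a universal constant $C_2$ such that every non-constant $f\colon\cube^n\to\cube$ is $C_2Q(f)$-critical.
\end{theorem}

The linear dependence on $Q(f)$ is optimal, because the parity of $n$ bits has criticality at least $n$.

The answer to (Q1) is negative, so Theorem~\ref{thm:formula} cannot be obtained by using Theorem~\ref{thm:tal} as a black box.

\begin{theorem}\label{thm:counter}
For infinitely many $n$ there is a Boolean function of $n$ variables which is $24$-degree-critical and has criticality at least $n^{1/4}/10$.
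\end{theorem}

However, a natural variant of (Q1) has a positive answer. A family $\cC$ of restrictions is \emph{downward closed} if fixing further variables in a member of $\cC$ always gives a member of $\cC$. We call $f$ \emph{conditionally $\lambda$-critical} if \eqref{eq:crit} holds after conditioning on any downward closed family of positive probability. We define \emph{conditionally $\lambda$-degree-critical} functions in the same way. This is the form in which switching lemmas are proved in \cite{H14,HMS23}.

\begin{theorem}\label{thm:cond}
Let $\lambda\geq1$. Every conditionally $\lambda$-degree-critical Boolean function is conditionally $12\lambda$-critical.
\end{theorem}

Our starting point is the paper of Przyby\l owski \cite{P24} on the influence of a set $\bi$ of variables. There, the probability that all the variables in $\bi$ matter jointly is studied through Tal's \emph{T-influence} $\|\partial_\bi f\|_2^2$ from \cite{T17}. The key fact is that the derivative $\partial_\bi f$ of a Boolean function takes values in a lattice. Hence the T-influence agrees with $\PP(\partial_\bi f\neq0)$ up to a factor $4^{|\bi|}$, and a counting problem becomes an $L^2$ problem.

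Tal \cite{T17} showed that sums of T-influences govern the degree of $f_\rho$. By Theorem~\ref{thm:counter} they do not govern its depth. We therefore \emph{localise} them, counting only those faces of the cube which lie inside a given set $B$. The proof then has two independent halves:
\begin{itemize}
\item a bound on the local influences, uniform in $B$, implies a switching lemma (Section~\ref{sec:switch});
\item such a bound holds for quantum algorithms (Section~\ref{sec:quantum}).
\end{itemize}
The examples behind Theorems~\ref{thm:sharp} and~\ref{thm:counter} are in Section~\ref{sec:ex}.

Finally, Theorem~\ref{thm:formula} determines how many leaves a decision tree for a formula may need. Let $\size(f)$ be the least number of leaves of a decision tree computing $f$.

\begin{corollary}\label{cor:size}
There is a universal constant $c>0$ such that if $f\colon\cube^n\to\cube$ is computed by a De Morgan formula of size at most $L$, where $L\geq n$, then
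\[
\size(f)\leq2^{\,n+1-cn^2/L}.
\]
\end{corollary}

The saving $n^2/L$ in the exponent has the optimal order, see Remark~\ref{rem:size}. For comparison, Santhanam \cite{S10} obtained a saving of $n/K^{O(1)}$ for $L=Kn$. Criticality $O(\sqrt L)$ alone would give a saving of order $n/\sqrt L$ by \cite{Ros19}.

\section{Notations}

Let $[n]=\{1,\ldots,n\}$. We consider functions on $\cube^V$ for $V\subseteq[n]$, and call them \emph{Boolean} if they take values in $\cube$. The uniform measure is denoted by $\mu$, and $\bx$ is a random point with law $\mu$. Bold letters $\bi,\bj,\bk$ stand for sets of variables. The point $x^{\oplus j}$ is $x$ with the $j$-th sign flipped. For $y\in\cube^\bi$, the point $x^{\bi\to y}$ is $x$ with the coordinates in $\bi$ overwritten by $y$.

The \emph{$\bi$-face} through $x$ is the set $\{x^{\bi\to y}\colon y\in\cube^\bi\}$. For $B\subseteq\cube^V$ we put
\[
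B_\bi:=\{x\colon\text{the $\bi$-face through $x$ is contained in }B\}.
\]
Note that $B_\varnothing=B$. Moreover, if $j\in\bi$, then $B_\bi$ is invariant under $x\mapsto x^{\oplus j}$ and is contained in $B_{\bi\setminus j}$.

A \emph{restriction} on $V$ is an element of $\{-1,1,*\}^V$, where $*$ marks the free variables. By $\rho(\bj,x)$ we denote the restriction which leaves exactly $\bj$ free and agrees with $x$ elsewhere. A $p$-random restriction can be sampled as $\rho(J,\bx)$, where $J$ is independent of $\bx$ and takes the value $\bj$ with probability
\[
\pi_p(\bj):=p^{|\bj|}(1-p)^{|V\setminus\bj|}.
\]

For a tuple $F=(f_1,\ldots,f_m)$ of Boolean functions, $F_\rho$ is the tuple of their restrictions. We write $D(F)$ for the least depth of a decision tree such that all the $f_a$ are constant at each leaf. If there are $s$ variables such that flipping any one of them changes the value $f(x)$, then $D(f)\geq s$, since all of them must be queried on input $x$.

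By convention, constant functions have formulas of size $0$. Substituting constants for some leaves of a formula gives a function whose formula size is at most the number of the remaining leaves.

\section{Basics of harmonic analysis}\label{sec:basic}

This section recalls the facts about derivatives that we need, introduces the local influences, and fixes the model of quantum computation.

Every real function on $\cube^V$ has a unique expansion $f=\sum_{\bi\subseteq V}\hat f(\bi)\chi_\bi$, where $\chi_\bi(x)=\prod_{j\in\bi}x_j$. Its degree is the largest $|\bi|$ with $\hat f(\bi)\neq0$.

\subsection{Derivative}

For a function $\phi$ on $\cube^V$ with values in a finite-dimensional Hilbert space, let
\begin{equation}\label{eq:der}
\partial_\bi\phi(x):=2^{-|\bi|}\sum_{y\in\cube^\bi}\phi(x^{\bi\to y})\prod_{j\in\bi}y_j .
\end{equation}
For real $f$ this equals $\sum_{\bj\supseteq\bi}\hat f(\bj)\chi_{\bj\setminus\bi}(x)$. Taking the derivative $\partial_\bi$ commutes with fixing variables outside $\bi$.

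Fix once and for all a linear order on the subsets of $[n]$.

\begin{defn}
The \emph{leading set} of a non-constant real function $h$ is the first set $\bi$ such that $|\bi|=\deg h$ and $\hat h(\bi)\neq0$.
\end{defn}

\begin{prop}\label{prop:lead}
Let $\bi$ be the leading set of $h$. Then $\partial_\bi h$ is a non-zero constant. Moreover, $\bi$ is the leading set of every restriction of $h$ which leaves the variables $\bi$ free.
\end{prop}

\begin{proof}
No proper superset of $\bi$ has a non-zero coefficient, so $\partial_\bi h\equiv\hat h(\bi)$.

For the second part it suffices to fix one variable $j\notin\bi$, say to $\varepsilon$. The new coefficient of a set $\bj\not\ni j$ is $\hat h(\bj)+\varepsilon\hat h(\bj\cup\{j\})$, which equals $\hat h(\bj)$ whenever $|\bj|\geq\deg h$. Hence the degree is unchanged, $\bi$ keeps its coefficient, and no new set of size $\deg h$ acquires a non-zero one.
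\end{proof}

\subsection{Local influence}

\begin{defn}
Let $B\subseteq\cube^V$. The \emph{local influence} of $\bi$ on $\phi$ in $B$ is
\[
\infl^B_\bi(\phi):=\EX\big[\mathbf 1_{B_\bi}(\bx)\,\|\partial_\bi\phi(\bx)\|^2\big].
\]
For $k\geq0$ and a Boolean function $f$ we further put
\[
\bI^B_k(\phi):=\sum_{|\bi|=k}\infl^B_\bi(\phi),\qquad
\bN^B_k(f):=\sum_{|\bi|=k}\PP\big(\bx\in B_\bi,\ \partial_\bi f(\bx)\neq0\big).
\]
\end{defn}

When $B$ is the whole cube we drop the superscript, and $\infl_\bi$ is the T-influence. In this case Parseval's identity gives, for real $f$,
\begin{equation}\label{eq:moment}
\bI_k(f)=\sum_{\bj}\binom{|\bj|}{k}\hat f(\bj)^2 .
\end{equation}

Up to normalisation, $\bN_k^B(f)$ counts the $k$-dimensional faces inside $B$ on which $f$ has full degree. The next proposition is the local form of the lattice argument from \cite{P24,T17}.

\begin{prop}\label{prop:lattice}
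Let $f$ be Boolean, $k\geq1$ and $B\subseteq\cube^V$. Then
\begin{enumerate}
\item[(i)] $\bN^B_k(f)\leq4^{k-1}\bI^B_k(f)$;
\item[(ii)] $\bN^B_k(f)\leq4^{k}\,\bI^B_k(g)$ for every real function $g$ with $\|f-g\|_\infty\leq2^{-k}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $|\bi|=k$. For $\phi=f$ the sum in \eqref{eq:der} consists of $2^k$ signs, so it is an even integer. Thus $\partial_\bi f(x)\neq0$ implies $|\partial_\bi f(x)|\geq2^{1-k}$, which gives (i). By \eqref{eq:der} we also have $|\partial_\bi(f-g)|\leq2^{-k}$. So at the same points $|\partial_\bi g(x)|\geq2^{-k}$, which gives (ii).
\end{proof}

\begin{defn}
The \emph{local growth} $\Lambda(f)$ of a Boolean function $f$ on $\cube^V$ is the least $\Lambda\geq1$ such that
\[
\bN^B_k(f)\leq\Lambda^k\mu(B)\qquad\text{for all }k\geq1\text{ and all }B\subseteq\cube^V .
\]
\end{defn}

It is finite, because $\bN^B_k(f)\leq\binom{|V|}k\mu(B)$.

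\begin{prop}\label{prop:hered}
For every restriction $\rho$ we have $\Lambda(f_\rho)\leq\Lambda(f)$.
\end{prop}

\begin{proof}
Let $W$ be the set of free variables of $\rho$ and let $B\subseteq\cube^W$. Extend the points of $B$ by the values fixed by $\rho$, obtaining $B'\subseteq\cube^V$. The set $B'_\bi$ is empty unless $\bi\subseteq W$. Therefore $\bN^{B'}_k(f)=2^{-|V\setminus W|}\bN^B_k(f_\rho)$, and also $\mu(B')=2^{-|V\setminus W|}\mu(B)$.
\end{proof}

\subsection{Quantum query algorithms}

We use the standard model, see \cite{BdW02}. Let $\cH$ be a finite-dimensional complex Hilbert space. Let $P_0,P_1,\ldots,P_n$ be the orthogonal projections onto the summands of an orthogonal decomposition of $\cH$. The \emph{query} to $x\in\cube^n$ is the self-adjoint unitary
\[
O_x:=P_0+\sum_{j=1}^nx_jP_j .
\]

\begin{defn}
A \emph{$T$-query state} is a function $\phi\colon\cube^n\to\cH$ of the form
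\[
\phi(x)=U_TO_xU_{T-1}O_x\cdots U_1O_x\phi_0,
\]
where the unit vector $\phi_0$ and the unitaries $U_1,\ldots,U_T$ do not depend on $x$.
\end{defn}

A $T$-query algorithm consists of a $T$-query state $\phi$ and an orthogonal projection $\Pi$. On input $x$ it outputs $1$ with probability $\|\Pi\phi(x)\|^2$, and otherwise it outputs $-1$. The number $Q(f)$ is the least $T$ for which some $T$-query algorithm outputs $f(x)$ with probability at least $2/3$ on every input. Running such an algorithm $r$ times independently and taking a majority vote is an $rT$-query algorithm.

The only substantial result that we use without proof is the following.

\begin{theorem}[\cite{R11}]\label{thm:reichardt}
There is a universal constant $C_R\geq1$ such that every function computed by a De Morgan formula of size $L$ satisfies $Q(f)\leq C_R\sqrt L$.
\end{theorem}

\section{The switching lemma for local influences}\label{sec:switch}

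In this section we show that the local growth controls the criticality. Proposition~\ref{prop:onestep} bounds the degree of $f_\rho$ under conditioning. Theorem~\ref{thm:multi} iterates this bound along a decision tree which keeps querying leading sets. The proof of Theorem~\ref{thm:cond} closes the section.

Querying monomials of top degree is an idea of Nisan and Smolensky, see \cite{BdW02,M04}. Induction under downward closed conditioning is due to H\aa stad \cite{H86,H14}. The two fit together thanks to Proposition~\ref{prop:lead}.

\begin{prop}\label{prop:onestep}
Let $f$ be Boolean, let $\cC$ be downward closed, and let $p\in[0,1)$ and $k\geq1$. Then
\[
\PP_p(\rho\in\cC,\ \deg f_\rho=k)\leq\Big(\frac{p\,\Lambda(f)}{1-p}\Big)^k\,\PP_p(\cC).
\]
\end{prop}

\begin{proof}
For $\bk\subseteq V$ let $B(\bk):=\{x\colon\rho(\bk,x)\in\cC\}$, so that
\[
\PP_p(\cC)=\sum_\bk\pi_p(\bk)\,\mu(B(\bk)).
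\]
Suppose that $\rho=\rho(\bj,x)$ lies in $\cC$ and that $\deg f_\rho=k$. Let $\bi\subseteq\bj$ be the leading set of $f_\rho$. Then $\partial_\bi f(x)\neq0$ by Proposition~\ref{prop:lead}. Moreover, for every $y$ in the $\bi$-face through $x$, the restriction $\rho(\bj\setminus\bi,y)$ arises from $\rho$ by fixing the variables $\bi$, so it lies in $\cC$. This says that $x\in B(\bj\setminus\bi)_\bi$. Hence
\[
\PP_p(\rho\in\cC,\ \deg f_\rho=k)\leq\sum_\bj\pi_p(\bj)\sum_{\substack{\bi\subseteq\bj\\|\bi|=k}}\PP\big(\bx\in B(\bj\setminus\bi)_\bi,\ \partial_\bi f(\bx)\neq0\big).
\]
Substitute $\bk=\bj\setminus\bi$ and note that $\pi_p(\bj)=(\frac p{1-p})^k\pi_p(\bk)$. After dropping the condition $\bi\cap\bk=\varnothing$, the right-hand side is at most
\[
\Big(\frac p{1-p}\Big)^k\sum_\bk\pi_p(\bk)\,\bN_k^{B(\bk)}(f)\leq\Big(\frac{p\,\Lambda(f)}{1-p}\Big)^k\sum_\bk\pi_p(\bk)\,\mu(B(\bk)).\qedhere
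\]
\end{proof}

The application to formulas requires handling many functions at once.

\begin{theorem}\label{thm:multi}
Let $m\geq1$ and let $F=(f_1,\ldots,f_m)$ be Boolean functions on $\cube^V$ with $\Lambda(f_a)\leq\Lambda$ for all $a$. Then for every downward closed family $\cC$, every $p\in[0,1]$ and every integer $t\geq1$,
\begin{equation}\label{eq:multi}
\PP_p\big(\rho\in\cC,\ D(F_\rho)\geq t\big)\leq2^{m-1}(12p\Lambda)^t\,\PP_p(\cC).
\end{equation}
\end{theorem}

\begin{proof}
Put $\theta:=12p\Lambda$. The statement is trivial for $\theta=0$ and for $\theta\geq1$, so let $0<\theta<1$. Then $p<1/2$, and therefore $p\Lambda/(1-p)\leq\theta/6$.

We keep $p$ and $\Lambda$ fixed and prove \eqref{eq:multi} for all integers $t$ by induction on $t$, simultaneously for all $V$, $m$, $F$ and $\cC$. For $t\leq0$ it holds because $\theta^t\geq1$.

Let $t\geq1$. For $a\in[m]$ and non-empty $\bi\subseteq V$, let $\cE(a,\bi)$ be the set of those $\rho\in\cC$ for which
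\begin{itemize}
\item the functions $(f_1)_\rho,\ldots,(f_{a-1})_\rho$ are constant, and
\item the function $(f_a)_\rho$ is non-constant and has leading set $\bi$.
\end{itemize}
These sets are pairwise disjoint, and they cover all $\rho\in\cC$ with $D(F_\rho)\geq1$. By Proposition~\ref{prop:onestep}, for every $a$ and every $k\geq1$,
\begin{equation}\label{eq:level}
\sum_{|\bi|=k}\PP_p\big(\cE(a,\bi)\big)\leq\PP_p\big(\rho\in\cC,\ \deg(f_a)_\rho=k\big)\leq(\theta/6)^k\,\PP_p(\cC).
\end{equation}

Fix $a$ and $\bi$, and let $k=|\bi|$. Every $\rho\in\cE(a,\bi)$ leaves $\bi$ free, so it is determined by its part $\rho'$ on $V\setminus\bi$. Let $\cC'$ be the family of all these $\rho'$. Then
\[
\PP_p\big(\cE(a,\bi)\big)=p^k\,\PP_p(\cC'),
\]
where the last probability refers to restrictions on $V\setminus\bi$.

We claim that $\cC'$ is downward closed. Take $\rho\in\cE(a,\bi)$ and fix some further variables outside $\bi$. The new restriction lies in $\cC$, and the first $a-1$ functions stay constant. By Proposition~\ref{prop:lead}, the leading set of the $a$-th function is still $\bi$. This proves the claim.

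For $z\in\cube^\bi$, let $F^z$ be the tuple obtained from $(f_a,\ldots,f_m)$ by fixing the variables $\bi$ to $z$. It consists of $m-a+1$ functions on $\cube^{V\setminus\bi}$. By Proposition~\ref{prop:hered}, each has local growth at most $\Lambda$. A decision tree may start by querying all of $\bi$, so for $\rho\in\cE(a,\bi)$ we have
\[
D(F_\rho)\leq k+\max_zD\big((F^z)_{\rho'}\big).
\]
A union bound over $z$ and the induction hypothesis for $t-k$ now give
\begin{align*}
\PP_p\big(\rho\in\cE(a,\bi),\ D(F_\rho)\geq t\big)
&\leq p^k\sum_z\PP_p\big(\rho'\in\cC',\ D((F^z)_{\rho'})\geq t-k\big)\\
&\leq2^k\cdot2^{m-a}\theta^{t-k}\,\PP_p\big(\cE(a,\bi)\big).
\end{align*}
Summing over $a$ and $\bi$ with the help of \eqref{eq:level}, we obtain
\[
\PP_p\big(\rho\in\cC,\ D(F_\rho)\geq t\big)\leq\theta^t\,\PP_p(\cC)\sum_{a=1}^m2^{m-a}\sum_{k\geq1}3^{-k}\leq2^{m-1}\theta^t\,\PP_p(\cC).\qedhere
\]
\end{proof}

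\begin{proof}[Proof of Theorem~\ref{thm:cond}]
By Theorem~\ref{thm:multi} with $m=1$, it suffices to show that a conditionally $\lambda$-degree-critical function $f$ on $\cube^n$ has $\Lambda(f)\leq\lambda$.

Fix a non-empty set $B$ and $k\in[n]$. Let $\cC$ consist of the restrictions all of whose completions lie in $B$. This family is downward closed. If $|\bi|=k$, $x\in B_\bi$ and $\partial_\bi f(x)\neq0$, then $\rho(\bi,x)\in\cC$ and $\deg f_{\rho(\bi,x)}=k$. Thus for $p\in(0,1)$,
\[
p^k(1-p)^{n-k}\,\bN^B_k(f)\leq\PP_p(\rho\in\cC,\ \deg f_\rho\geq k)\leq(p\lambda)^k\,\PP_p(\cC).
\]
Divide by $p^k$ and let $p\to0$. Since $\PP_p(\cC)\to\mu(B)$, we get $\bN_k^B(f)\leq\lambda^k\mu(B)$.
\end{proof}

\begin{remark}
The proof shows that the local growth, the conditional degree-criticality and the conditional criticality of any Boolean function lie within a factor $12$ of one another.
\end{remark}

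\section{Proof of Theorem~\ref{thm:quantum}}\label{sec:quantum}

Our goal here is to bound $\Lambda(f)$ by a multiple of $Q(f)$. Proposition~\ref{prop:state} estimates the local influences of a $T$-query state. Proposition~\ref{prop:approx} produces a state which approximates $f$ well enough for the lattice argument.

We follow the algorithm one query at a time, in the spirit of the hybrid argument \cite{BBBV97} and of Zhandry's recording technique \cite{Z19}. For $k=1$ the resulting estimate is essentially the known bound on the spectral sensitivity in terms of $Q(f)$, see \cite{ABKRT21}.

\begin{prop}\label{prop:state}
Let $\phi$ be a $T$-query state. For every $B\subseteq\cube^n$ and every $k\geq0$,
\[
\bI^B_k(\phi)\leq\binom Tk\mu(B).
\]
\end{prop}

\begin{proof}
For $k=0$ equality holds, because $\|\phi(x)\|=1$. For $T=0$ and $k\geq1$ both sides vanish. By Pascal's rule and induction on $T$, it is enough to prove that for $k\geq1$ and a unitary $U$, the function $\psi(x):=UO_x\phi(x)$ satisfies
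\begin{equation}\label{eq:pascal}
\bI^B_k(\psi)\leq\bI^B_k(\phi)+\bI^B_{k-1}(\phi).
\end{equation}

Let $|\bi|=k$. The operators $U$ and $P_j$ do not depend on $x$, so they commute with $\partial_\bi$. As $U$ is unitary and the $P_j$ have orthogonal ranges,
\[
\|\partial_\bi\psi\|^2=\|P_0\partial_\bi\phi\|^2+\sum_{j=1}^n\|\partial_\bi(x_jP_j\phi)\|^2 .
\]
For $j\notin\bi$, the $j$-th summand equals $\|P_j\partial_\bi\phi\|^2$. These summands and the first term add up to at most $\|\partial_\bi\phi\|^2$.

For $j\in\bi$, put $u:=\partial_{\bi\setminus j}(P_j\phi)$. By \eqref{eq:der},
\[
\partial_\bi(x_jP_j\phi)(x)=\tfrac12\big(u(x)+u(x^{\oplus j})\big).
\]
By convexity, the squared norm of this vector is at most $\frac12(\|u(x)\|^2+\|u(x^{\oplus j})\|^2)$. The set $B_\bi$ is invariant under flipping $j$ and is contained in $B_{\bi\setminus j}$. Therefore
\[
\EX\big[\mathbf 1_{B_\bi}\|\partial_\bi(x_jP_j\phi)\|^2\big]\leq\EX\big[\mathbf 1_{B_\bi}\|u\|^2\big]\leq\infl^B_{\bi\setminus j}(P_j\phi).
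\]
Altogether,
\[
\infl^B_\bi(\psi)\leq\infl^B_\bi(\phi)+\sum_{j\in\bi}\infl^B_{\bi\setminus j}(P_j\phi).
\]
We sum this over $\bi$ and write $\bk=\bi\setminus j$. Using orthogonality once more, the last terms contribute
\[
\sum_{|\bk|=k-1}\ \sum_{j\in[n]\setminus\bk}\infl^B_\bk(P_j\phi)\leq\sum_{|\bk|=k-1}\infl^B_\bk(\phi)=\bI^B_{k-1}(\phi).
\]
This proves \eqref{eq:pascal}.
\end{proof}

\begin{prop}\label{prop:approx}
Let $f\colon\cube^n\to\cube$ and $k\geq1$. There are a $50kQ(f)$-query state $\phi$ and a unit vector $v$ such that $g(x):=\langle v,\phi(x)\rangle$ is real and $\|f-g\|_\infty\leq2^{-k}$.
\end{prop}

\begin{proof}
Take the majority vote of $25k$ runs of an optimal algorithm for $f$. By Hoeffding's inequality, the error probability is at most $\e^{-25k/18}\leq4^{-k}\leq2^{-k-1}$.

Write the final state of the new algorithm as $W_xv$, where $W_x$ is the product of its unitaries and its $25kQ(f)$ queries. Let $\Pi$ be its projection. Since $O_x^*=O_x$ and $2\Pi-\mathrm{Id}$ is unitary,
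\[
\phi(x):=W_x^*(2\Pi-\mathrm{Id})W_xv
\]
is a $50kQ(f)$-query state. The number $\langle v,\phi(x)\rangle=2\|\Pi W_xv\|^2-1$ is the expected output on $x$, so it differs from $f(x)$ by at most $2\cdot2^{-k-1}$.
\end{proof}

\begin{corollary}\label{cor:growth}
Every Boolean function satisfies $\Lambda(f)\leq544\max\{Q(f),1\}$.
\end{corollary}

\begin{proof}
Fix $k\geq1$ and $B$, and take $\phi$, $v$ and $g$ from Proposition~\ref{prop:approx}. Pointwise, $|\partial_\bi g|=|\langle v,\partial_\bi\phi\rangle|\leq\|\partial_\bi\phi\|$. Hence Propositions~\ref{prop:lattice}(ii) and~\ref{prop:state}, together with the bound $\binom Tk\leq(\e T/k)^k$, give
\[
\bN^B_k(f)\leq4^k\,\bI_k^B(\phi)\leq4^k\binom{50kQ(f)}{k}\mu(B)\leq\big(200\e\,Q(f)\big)^k\mu(B).
\]
It remains to note that $200\e<544$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quantum}]
A non-constant $f$ has $Q(f)\geq1$. Apply Theorem~\ref{thm:multi} with $m=1$ and with $\cC$ the family of all restrictions. By Corollary~\ref{cor:growth}, the statement follows with $C_2=12\cdot544$.
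\end{proof}

\begin{remark}
Proposition~\ref{prop:state} uses the factorisation of the algorithm into single queries, and not only the degree of its acceptance probability. We do not know whether Theorem~\ref{thm:quantum} remains true with the approximate degree in place of $Q(f)$.
\end{remark}

\section{Proof of Theorem~\ref{thm:formula}}\label{sec:formula}

Theorems~\ref{thm:quantum} and~\ref{thm:reichardt} already answer (Q2). To gain the extra factor $\sqrt t$, we cut the formula into $O(t)$ pieces of size $O(L/t)$ and apply Theorem~\ref{thm:multi} to all of them together. Such decompositions were used by Impagliazzo, Meka and Zuckerman \cite{IMZ12} and by Tal \cite{T14}. We give a short proof of the version we need.

\begin{prop}\label{prop:cut}
Let $f$ be computed by a De Morgan formula of size at most $L$, and let $\ell\geq1$ be a real number. There are $m\leq16(L/\ell+1)$ Boolean functions $f_1,\ldots,f_m$, each of formula size at most $4\ell$, such that the values $f_1(x),\ldots,f_m(x)$ determine $f(x)$.
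\end{prop}

\begin{proof}
We allow leaves of two kinds: literals, of weight $1$, and \emph{markers}, of weight $\ell$. The weight of a formula is the total weight of its leaves. At the start there are no markers.

As long as the current formula has weight greater than $2\ell$, choose a minimal subformula of weight greater than $2\ell$. It is not a leaf, and both its children have weight at most $2\ell$, so its weight is at most $4\ell$. Cut it off, call it a \emph{piece}, and put a new marker in its place. Each cut lowers the weight by more than $\ell$, so there are at most $L/\ell$ cuts. The formula which remains at the end is the last piece.

Every piece has at most $4$ markers and at most $4\ell$ literal leaves. For each piece, list the at most $16$ functions obtained by substituting constants for its markers. Every marker in a piece stands for a piece which was cut earlier. Thus, knowing the values of all the listed functions at $x$, we can evaluate the pieces in the order of cutting. The last one gives $f(x)$.
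\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
The function $f$ depends on at most $L$ variables, so we may assume that $t\leq L$. Apply Proposition~\ref{prop:cut} with $\ell=L/t$. We obtain a tuple $F$ of $m\leq16(t+1)\leq32t$ functions such that $D(f_\rho)\leq D(F_\rho)$ for every $\rho$.

By Theorem~\ref{thm:reichardt} and Corollary~\ref{cor:growth}, each of these functions has local growth at most $1088\,C_R\sqrt{L/t}$. Therefore Theorem~\ref{thm:multi} yields
\[
\PP_p\big(D(f_\rho)\geq t\big)\leq2^{32t}\Big(12\cdot1088\,C_R\,p\sqrt{L/t}\Big)^t,
\]
and we may take $C_1=2^{46}C_R$.
\end{proof}

\begin{remark}
The proofs show that Theorems~\ref{thm:formula} and~\ref{thm:quantum} also hold after conditioning on any downward closed family. We have not tried to optimise the constants.
\end{remark}

It remains to derive the bound on the size of decision trees.

\begin{proof}[Proof of Corollary~\ref{cor:size}]
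Fix $\bj\subseteq[n]$. Consider the tree which first queries all the variables outside $\bj$ and then runs a shallowest tree for the restricted function. Counting its leaves gives
\[
2^{|\bj|}\size(f)\leq2^n\,\EX\big[2^{D(f_{\rho(\bj,\bx)})}\big].
\]
Averaging over $\bj$ with the weights $\pi_p(\bj)$, we get
\begin{equation}\label{eq:size}
(1+p)^n\size(f)\leq2^n\,\EX_p\big[2^{D(f_\rho)}\big],
\end{equation}
where $\EX_p$ is the expectation under $\PP_p$.

Let $b:=16C_1^2p^2L$. By Theorem~\ref{thm:formula} and the inequality $b/t\leq\e^{b/t}$,
\[
\EX_p\big[2^{D(f_\rho)}\big]\leq1+\sum_{t\geq1}2^t\Big(C_1p\sqrt{L/t}\Big)^t=1+\sum_{t\geq1}2^{-t}(b/t)^{t/2}\leq2\e^{b/2}.
\]
Choose $p=n/(32C_1^2L)$, which is at most $1$. Then $b/2=pn/4$ and $(1+p)^n\geq\e^{pn/2}$. Hence \eqref{eq:size} gives
\[
\size(f)\leq2^{n+1}\e^{-pn/4}=2^{n+1}\exp\Big(-\frac{n^2}{128C_1^2L}\Big).\qedhere
\]
\end{proof}

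\section{The examples}\label{sec:ex}

Both our examples take as inputs the parities of disjoint blocks of $w$ variables. The reason is that a block with at least one free variable behaves like a free variable. This happens independently for different blocks, with probability
\begin{equation}\label{eq:block}
1-(1-p)^w\geq1-\e^{-pw}\geq\tfrac12\min\{1,pw\}.
\end{equation}

\subsection{Sharpness for formulas}

\begin{example}\label{ex:and}
Let $w$ be a power of $2$ and let $A_1,\ldots,A_t$ be disjoint blocks of $w$ variables. Define $G_{t,w}(x)=1$ if $\chi_{A_j}(x)=1$ for all $j$, and $G_{t,w}(x)=-1$ otherwise.

The identity $u\oplus v=(u\wedge\neg v)\vee(\neg u\wedge v)$, applied recursively, gives formulas of size $w^2$ for the parity of $w$ bits and for its negation. So $G_{t,w}$ has a formula of size $tw^2$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $w$ be the largest power of $2$ with $tw^2\leq L$, so that $w\geq\frac12\sqrt{L/t}$. Take $f=G_{t,w}$.

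If every block has a free variable, then $f_\rho$ takes the value $1$ at some point. Flipping any free variable at that point changes the value, so $D(f_\rho)\geq t$. By \eqref{eq:block}, this event has probability at least
\[
\big(\tfrac12\min\{1,pw\}\big)^t\geq\big(\tfrac14\min\{1,p\sqrt{L/t}\}\big)^t.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:size}
The function $G_{t,w}$ has $n=tw$ variables and a formula of size $L=tw^2$. It takes the value $1$ at $2^{n-t}$ points, and at each of them every decision tree must read all the variables. Thus $\size(G_{t,w})\geq2^{n-t}=2^{n-n^2/L}$, which matches Corollary~\ref{cor:size}.
\end{remark}

\subsection{Degree-criticality does not bound criticality}

Let us describe the idea first. If a function of degree $N$ is switched on only on an event of probability $2^{-N}$, then all its T-influences become small, and so does its degree-criticality. On the other hand, the factor $2^{-N}$ changes the bound \eqref{eq:crit} at $t=N$ only by a constant factor in $\lambda$. So we need a function of degree at most $N$ which keeps depth $N$, with probability $2^{-O(N)}$, when $p$ is small. We build it from the function of Nisan and Szegedy \cite{NS94} whose sensitivity is much larger than its degree.

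\begin{example}\label{ex:mask}
Let $E(u_1,u_2,u_3):=\frac12(u_1u_2+u_2u_3+u_3u_1-1)$. This function is $1$ if the three signs are equal, and $-1$ otherwise. For $h\geq2$, let $E_h$ be the complete ternary tree of depth $h$ with the gate $E$ at every inner node. It has $N:=3^h$ variables and degree at most $2^h$. By induction on $h$, we have $E_h(1,\ldots,1)=1$, and flipping any single variable of this input changes the value.

Let $w:=\lfloor(3/2)^h\rfloor$. Take disjoint blocks $A_1,\ldots,A_N$ of $w$ variables $x_i$, and $N$ further variables $y_1,\ldots,y_N$. Define
\[
H(x,y):=\begin{cases}E_h\big(\chi_{A_1}(x),\ldots,\chi_{A_N}(x)\big)&\text{if }y=(1,\ldots,1),\\1&\text{otherwise.}\end{cases}
\]
This is a Boolean function of $n=N(w+1)$ variables.
\end{example}

\begin{prop}\label{prop:Hdeg}
The function $H$ is $24$-degree-critical.
\end{prop}

\begin{proof}
We have
\[
H-1=\big(E_h(\chi_{A_1},\ldots,\chi_{A_N})-1\big)\prod_{j=1}^N\frac{1+y_j}2 .
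\]
Hence $\deg H\leq2^hw+N\leq2N$ and $\|H-1\|_2^2\leq4\cdot2^{-N}$. The binomial theorem gives $\binom{2N}k3^{-k}\leq(4/3)^{2N}\leq2^N$. So by \eqref{eq:moment}, for every $k\geq1$,
\[
\bI_k(H)\leq\binom{2N}k\cdot4\cdot2^{-N}\leq4\cdot3^k .
\]

If $\rho=\rho(J,\bx)$ and $\deg H_\rho=k$, then the leading set $\bi$ of $H_\rho$ satisfies $\bi\subseteq J$ and $\partial_\bi H(\bx)\neq0$. A union bound and Proposition~\ref{prop:lattice}(i) give
\[
\PP_p(\deg H_\rho=k)\leq p^k\,\bN_k(H)\leq p^k4^{k-1}\,\bI_k(H)\leq(12p)^k .
\]
For $p\leq1/24$, summing over $k\geq t$ yields $\PP_p(\deg H_\rho\geq t)\leq2(12p)^t\leq(24p)^t$. For larger $p$ the required bound is trivial.
\end{proof}

\begin{prop}\label{prop:Hcrit}
The criticality of $H$ is at least $w/4$.
\end{prop}

\begin{proof}
Take $p=1/w$. Consider the event that no $y_j$ is fixed to $-1$ and that every block has a free variable. By \eqref{eq:block} and independence, it has probability at least $4^{-N}$.

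On this event, $\rho$ has a completion in which all the $y_j$ and all the parities $\chi_{A_j}$ are equal to $1$. At this point, flipping a free variable of any block changes the value of $H$, so $D(H_\rho)\geq N$. If $H$ is $\lambda$-critical, then \eqref{eq:crit} with $t=N$ gives $4^{-N}\leq(\lambda/w)^N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
We have $n\leq2Nw\leq2(9/2)^h$. Since $(3/2)^4>9/2$, it follows that
\[
w\geq\tfrac12(3/2)^h\geq\tfrac12(n/2)^{1/4}.
\]
Hence $w/4\geq n^{1/4}/10$, and Propositions~\ref{prop:Hdeg} and~\ref{prop:Hcrit} complete the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABKRT21} S.~Aaronson, S.~Ben-David, R.~Kothari, S.~Rao and A.~Tal, \emph{Degree vs.\ approximate degree and quantum implications of Huang's sensitivity theorem}, Proc. 53rd STOC, 2021.

\bibitem{AIK22} S.~Aaronson, D.~Ingram and W.~Kretschmer, \emph{The acrobatics of BQP}, Proc. 37th CCC, 2022.

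\bibitem{BBBV97} C.~H. Bennett, E.~Bernstein, G.~Brassard and U.~Vazirani, \emph{Strengths and weaknesses of quantum computing}, SIAM J. Comput. \textbf{26} (1997).

\bibitem{BdW02} H.~Buhrman and R.~de Wolf, \emph{Complexity measures and decision tree complexity: a survey}, Theoret. Comput. Sci. \textbf{288} (2002).

\bibitem{HMS23} P.~Harsha, T.~Molli and A.~Shankar, \emph{Criticality of $\mathrm{AC}^0$-formulae}, Proc. 38th CCC, 2023; arXiv:2212.08397.

\bibitem{H86} J.~H\aa stad, \emph{Almost optimal lower bounds for small depth circuits}, Proc. 18th STOC, 1986.

\bibitem{H98} J.~H\aa stad, \emph{The shrinkage exponent of de Morgan formulas is 2}, SIAM J. Comput. \textbf{27} (1998).

\bibitem{H14} J.~H\aa stad, \emph{On the correlation of parity and small-depth circuits}, SIAM J. Comput. \textbf{43} (2014).

\bibitem{IMZ12} R.~Impagliazzo, R.~Meka and D.~Zuckerman, \emph{Pseudorandomness from shrinkage}, Proc. 53rd FOCS, 2012.

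\bibitem{KRT17} I.~Komargodski, R.~Raz and A.~Tal, \emph{Improved average-case lower bounds for De Morgan formula size: matching worst-case lower bound}, SIAM J. Comput. \textbf{46} (2017).

\bibitem{M04} G.~Midrijanis, \emph{Exact quantum query complexity for total Boolean functions}, arXiv:quant-ph/0403168, 2004.

\bibitem{NS94} N.~Nisan and M.~Szegedy, \emph{On the degree of Boolean functions as real polynomials}, Comput. Complexity \textbf{4} (1994).

\bibitem{P24} T.~Przyby\l owski, \emph{KKL theorem for the influence of a set of variables}, arXiv preprint, 2024.

\bibitem{R11} B.~W. Reichardt, \emph{Reflections for quantum query algorithms}, Proc. 22nd SODA, 2011.

\bibitem{Ros19} B.~Rossman, \emph{Criticality of regular formulas}, Proc. 34th CCC, LIPIcs \textbf{137}, 2019, 1:1--1:28.

\bibitem{S10} R.~Santhanam, \emph{Fighting perebor: new and improved algorithms for formula and QBF satisfiability}, Proc. 51st FOCS, 2010.

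\bibitem{T14} A.~Tal, \emph{Shrinkage of De Morgan formulae by spectral techniques}, Proc. 55th FOCS, 2014.

\bibitem{T17} A.~Tal, \emph{Tight bounds on the Fourier spectrum of $\mathrm{AC}^0$}, Proc. 32nd CCC, 2017.

\bibitem{W26} Y.~Wang, \emph{Separating QMA from the QCMA hierarchy via a switching lemma for polynomials}, arXiv:2611.23693, 2026.

\bibitem{Z19} M.~Zhandry, \emph{How to record quantum queries, and applications to quantum indifferentiability}, Proc. CRYPTO, 2019.

\end{thebibliography}

\end{document}
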